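# BOREL'S CONJECTURE AT AN INACCESSIBLE CARDINAL

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, relative to a supercompact cardinal, it is consistent that $\kappa$ is inaccessible (even supercompact) and every strong measure zero subset of $2^\kappa$ has size at most $\kappa$. This settles the inaccessible case of the generalised Borel conjecture, left open by Halko and Shelah. The model is a Radin extension. It also satisfies $\mathrm{add}(\mathcal M_\kappa)<\mathfrak b_\kappa$ and $\mathfrak d_\kappa<\mathrm{cof}(\mathcal M_\kappa)$, and every successor cardinal in $(\kappa,2^\kappa]$ occurs in it as a localisation and as an anti-localisation cardinal.

## 1. Introduction

This paper studies the strong measure zero ideal through its approximations, that is, through the families obtained by fixing the sizes of the covering intervals. On the Cantor space, Yorioka [Yor02] turned these families into $\sigma$-ideals. Klausner and Mejía [KM22] forced uncountably many of their uniformity numbers apart, which was later improved to continuum many [CKM24]. We use the corresponding families on $2^\kappa$ to decide whether the strong measure zero ideal can be trivial there. We begin with the definitions.

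**Notation 1.1.** Unless stated otherwise, $\kappa$ is strongly inaccessible. Subsets of $\kappa$ are identified with their characteristic functions.

1. "For all large $\alpha$" means "for all but boundedly many $\alpha<\kappa$". We write $f\leq^* g$ if $f(\alpha)\le g(\alpha)$ for all large $\alpha$, and likewise $f<^*g$.
2. For $t\in2^{<\kappa}$, let $[t]:=\{x\in2^\kappa\mid t\subseteq x\}$.
3. For $\sigma\in(2^{<\kappa})^\kappa$, let $\mathrm{ht}_\sigma(\alpha):=\operatorname{dom}\sigma(\alpha)$, and let $[\sigma]_\infty$ be the set of all $x$ lying in $[\sigma(\alpha)]$ for unboundedly many $\alpha$.

**Definition 1.2.** For $f\in\kappa^\kappa$, let
$$\mathcal J_f:=\{X\subseteq2^\kappa\mid\exists\,\sigma\colon X\subseteq[\sigma]_\infty\text{ and }\mathrm{ht}_\sigma=f\}.$$
The members of $\mathcal{SN}_\kappa:=\bigcap_f\mathcal J_f$ are the *strong measure zero* sets. The *Borel conjecture at $\kappa$*, denoted by $\mathrm{BC}(\kappa)$, states that $\mathcal{SN}_\kappa=[2^\kappa]^{\le\kappa}$.

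The ideal is due to Halko [Hal96], who only requires $X\subseteq\bigcup_\alpha[\sigma(\alpha)]$. Splitting $\kappa$ into $\kappa$ many unbounded sets shows that the two definitions agree.

For $\kappa=\omega$, the conjecture is consistent by Laver's theorem [Lav76]. Halko and Shelah [HS01] refuted it for every successor cardinal $\kappa=\kappa^{<\kappa}$. For inaccessible $\kappa$, the closest result we know of is due to Chapman and Schürz [CS], who forced $\mathcal{SN}_\kappa=[2^\kappa]^{\le\kappa^+}$ with $2^\kappa=\kappa^{++}$. This leaves the following problem (see [HS01, KLLS16]).

**Question A.** *Is it consistent that $\mathrm{BC}(\kappa)$ holds for an inaccessible $\kappa$?*

The difficulty is best explained in terms of cardinal characteristics.

**Definition 1.3.** Give $2^\kappa$ the topology generated by the sets $[t]$, and let $\mathcal M_\kappa$ be the ideal of unions of $\kappa$ many nowhere dense sets. The unbounding and dominating numbers of $\langle\kappa^\kappa,\le^*\rangle$ are $\mathfrak b_\kappa$ and $\mathfrak d_\kappa$.

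For cardinal-valued $c,h\in\kappa^\kappa$, a *slalom* is a member $\varphi$ of $\prod_\alpha[c(\alpha)]^{\le h(\alpha)}$. It *localises* $y\in\prod c$ if $y(\alpha)\in\varphi(\alpha)$ for all large $\alpha$, and $y$ *avoids* it if $y(\alpha)\notin\varphi(\alpha)$ for all large $\alpha$. As in [KM22], the *localisation* and *anti-localisation cardinals* are:

- $\mathfrak v^\forall_{c,h}$, the least size of a subset of $\prod c$ that no single slalom localises;
- $\mathfrak c^\forall_{c,h}$, the least number of slaloms needed to localise all members of $\prod c$;
- $\mathfrak v^\exists_{c,h}$, the least size of a set $E\subseteq\prod c$ such that each slalom is avoided by a member of $E$;
- $\mathfrak c^\exists_{c,h}$, the least size of a set of slaloms that no single member of $\prod c$ avoids.

By section 2, $\mathrm{BC}(\kappa)$ implies $\mathrm{cov}(\mathcal M_\kappa)<\mathfrak b_\kappa$. So one has to add dominating functions while avoiding Cohen subsets of $\kappa$. Khomskii, Koelbing, Laguzzi and Wohofsky [KKLW23] showed that the natural higher versions of Laver forcing cannot do this. Shelah [She20] forced $\mathrm{cov}(\mathcal M_\kappa)<\mathfrak d_\kappa$ from a supercompact cardinal, but to our knowledge the following question on the higher Cichoń diagram (see [BBFM18]) has also remained open.

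**Question B.** *For inaccessible $\kappa$, is $\mathrm{add}(\mathcal M_\kappa)<\mathfrak b_\kappa$ consistent? Is $\mathfrak d_\kappa<\mathrm{cof}(\mathcal M_\kappa)$?*

We give positive answers to both questions.

**Main Theorem.** *Let $\kappa$ be supercompact.*

*(a) In some forcing extension, $\kappa$ is supercompact, $\mathrm{BC}(\kappa)$ holds, and*
$$\mathrm{add}(\mathcal M_\kappa)<\mathfrak b_\kappa=\mathfrak d_\kappa<\mathrm{cof}(\mathcal M_\kappa).$$

*(b) Let $\kappa<\lambda\le\mu=\mu^\kappa$ with $\lambda$ regular. In some forcing extension preserving all regular cardinals $\ge\kappa$, the cardinal $\kappa$ is inaccessible and*
$$\begin{gathered}\mathrm{add}(\mathcal M_\kappa)=\mathrm{cov}(\mathcal M_\kappa)=\mathrm{non}(\mathcal{SN}_\kappa)=\kappa^+,\qquad\mathfrak b_\kappa=\mathfrak d_\kappa=\lambda,\\ \mathrm{non}(\mathcal M_\kappa)=\mathrm{cof}(\mathcal M_\kappa)=\mathrm{cov}(\mathcal{SN}_\kappa)=2^\kappa=\mu.\end{gathered}$$
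*In this extension, $\mathrm{BC}(\kappa)$ holds if and only if $\lambda>\kappa^+$.*

*In both models, every successor cardinal in $(\kappa,2^\kappa]$ equals $\mathfrak v^\forall_{c,h}=\mathfrak c^\forall_{c,h}=\mathfrak v^\exists_{c,h}=\mathfrak c^\exists_{c,h}$ for some $c,h$.*

One inaccessible cardinal is not enough to obtain $\mathrm{BC}(\kappa)$ (Proposition 2.5). The last clause of the theorem is a by-product; for earlier separations of such cardinals at $\kappa$, see van der Vlugt [vdV25].

We replace Laver's iteration by a single Radin forcing, whose measures play the role of the stages. A measure that can be isolated from the others yields a function $f_\xi$, which acts like a Laver real. Names for $\kappa^+$ many different subsets of $\kappa$ remain different when reflected along any sufficiently late measure. A counting argument then shows that a member of $\mathcal J_{f_\xi}$ contains at most $\kappa$ many of these sets.

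Several ingredients come from earlier work. The counting argument is modelled on the ultrafilter version of Laver's argument in [GKSW14]. Reflecting names along one measure is the idea behind Woodin's proof that Radin forcing can destroy $\diamondsuit_\kappa$ (see [BN19]). The use of long measure sequences and repeat points to preserve large cardinals goes back to Radin [Rad82] and Mitchell [Mit82]. Ben-Neria and Gitik [BNG15] used Radin-type forcing to increase the splitting number at $\kappa$, and hence $\mathfrak b_\kappa$ by [RS17].

Section 2 contains the ZFC results. In section 3, we review Radin forcing, prove the counting lemma and apply it to the ground model's subsets of $\kappa$. Section 4 constructs the measure sequences we need, and section 5 treats arbitrary names and proves the Main Theorem. Section 6 lists open problems.

## 2. Strong Measure Zero and Cardinal Characteristics

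We start with the usual connection to category.

**Lemma 2.1.** *Let $f\in\kappa^\kappa$. Every subset of $2^\kappa$ of size less than $\mathrm{cov}(\mathcal M_\kappa)$ is in $\mathcal J_f$, and $2^\kappa$ is the union of $\mathrm{non}(\mathcal M_\kappa)$ many members of $\mathcal J_f$.*

*Proof.* Increasing $f$ shrinks $\mathcal J_f$, so assume $f\ge1$. Concatenation identifies $\prod_\alpha2^{f(\alpha)}$ with $2^\kappa$. For each $x$, the set $H_x:=\{\sigma\mid x\in[\sigma]_\infty\}$ is an intersection of $\kappa$ many dense open sets. Fewer than $\mathrm{cov}(\mathcal M_\kappa)$ many $H_x$ have a common point, and a non-meagre set meets every $H_x$. ☐

**Definition 2.2.** A set $X\subseteq2^\kappa$ is *$f$-Luzin* if $|X|>\kappa$ and $|X\cap Y|\le\kappa$ for every $Y\in\mathcal J_f$.

**Corollary 2.3.** *If there is an $f$-Luzin set of size $2^\kappa$, then*
$$\mathrm{add}(\mathcal M_\kappa)=\mathrm{cov}(\mathcal M_\kappa)=\mathrm{non}(\mathcal{SN}_\kappa)=\kappa^+,\qquad\mathrm{non}(\mathcal M_\kappa)=\mathrm{cof}(\mathcal M_\kappa)=\mathrm{cov}(\mathcal{SN}_\kappa)=2^\kappa.$$

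*Proof.* All six cardinals lie between $\kappa^+$ and $2^\kappa$. No subset of the Luzin set of size $\kappa^+$ is in $\mathcal J_f$, and $2^\kappa$ many members of $\mathcal J_f$ are needed to cover the Luzin set. Now apply Lemma 2.1. ☐

**Lemma 2.4.** *Assume that $h(\alpha)$ is infinite and $c(\alpha)=h(\alpha)^+$ for all $\alpha$. If $\nu$ is regular and $\langle y_\zeta\mid\zeta<\nu\rangle$ is $<^*$-increasing and cofinal in $\prod c$, then the four localisation and anti-localisation cardinals for $c,h$ equal $\nu$.*

*Proof.* Viewing ordinals as sets, each $y_\zeta$ is also a slalom, and every slalom is eventually contained in one of these. Hence fewer than $\nu$ many functions are localised by a single $y_\zeta$, and fewer than $\nu$ many slaloms are avoided by a single $y_\zeta$. This gives the four lower bounds. The family of all $y_\zeta$ witnesses the four upper bounds. ☐

Next we record two necessary conditions for $\mathrm{BC}(\kappa)$. The first adapts a classical argument of Rothberger. The second adapts Solovay's construction of Kurepa families; compare [GS13] for a different generalisation of Borel's conjecture.

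**Proposition 2.5.** *If $\mathrm{BC}(\kappa)$ holds, then (a) $\mathfrak b_\kappa>\kappa^+$, and (b) $\kappa^+$ is inaccessible in $L$.*

*Proof.* (a) Assume $\mathfrak b_\kappa=\kappa^+$. Using the closure points of an unbounded family, construct distinct clubs $\langle C_i\mid i<\kappa^+\rangle$, decreasing modulo bounded sets, such that no club is almost contained in all of them. Each club is then contained in at most $\kappa$ many $C_i$. We show that $\{C_i\mid i<\kappa^+\}\in\mathcal{SN}_\kappa$.

Given $f$, let $D$ be the club of strong limit cardinals closed under $f$. For consecutive points $\delta<\delta'$ of $D$, use the indices $\alpha\in(\delta,\delta')$ to list all subsets $t_\alpha$ of $\delta+1$. View them as members of $2^\kappa$, and put $\sigma(\alpha):=t_\alpha{\restriction}f(\alpha)$. This covers every $C_i$ that misses one of the intervals $(\delta,\delta')$. The other $C_i$ contain all limit points of $D$, so there are at most $\kappa$ many of them. Cover these using the indices in $D$.

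(b) Otherwise $\kappa^+$ is a successor cardinal in $L$. Then $0^\#$ does not exist, and $L[A]$ computes $\kappa^+$ correctly for some $A\subseteq\kappa$. Fix $X\subseteq2^\kappa\cap L[A]$ of size $\kappa^+$. By Jensen's covering lemma, for each singular cardinal $\delta<\kappa$ there is $\gamma_\delta<\delta^+$ such that $L_{\gamma_\delta}$ contains a witness to the singularity of $\delta$.

For $x\in X$, choose a model $L_\nu[A]$ of $\mathrm{ZFC}^-$ containing $x$, $A$ and $\kappa$. For club many $\delta$, some elementary submodel containing these three objects meets $\kappa$ in $\delta$. Its collapse $L_{\bar\nu}[A\cap\delta]$ contains $x{\restriction}\delta$ and thinks that $\delta$ is regular. If $\delta$ is a singular cardinal, it follows that $\bar\nu<\gamma_\delta$, so $x{\restriction}\delta\in L_{\gamma_\delta}[A\cap\delta]$.

By (a), one club $C$ works for all members of some $Y\subseteq X$ of size $\kappa^+$. Given $f$, choose a singular cardinal $\delta\in C$ closed under $f$. List $\{x{\restriction}\delta\mid x\in Y\}$ as $\{t_\alpha\mid\alpha<\delta\}$. The sets $[t_\alpha{\restriction}f(\alpha)]$ cover $Y$. So $Y\in\mathcal{SN}_\kappa$, a contradiction. ☐

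## 3. A First Example

We show that Radin forcing turns the ground model's $2^\kappa$ into a Luzin set. The argument is arranged so that it applies to other sets later. Our reference for Radin forcing is [Git10, section 5].

**Definition 3.1.** Let $j\colon V\to M$ be elementary with critical point $\kappa$. A sequence $u=\langle u(\xi)\mid\xi<\ell_u\rangle$ is *derived from $j$* if $u(0)=\kappa$ and, for $0<\xi<\ell_u$, we have $u{\restriction}\xi\in j(V_\kappa)$ and
$$u(\xi)=\{A\subseteq V_\kappa\mid u{\restriction}\xi\in j(A)\}.$$
Write $\kappa_u:=u(0)$ and $F(u):=\bigcap_{0<\xi<\ell_u}u(\xi)$. We also admit the sequences $\langle\alpha\rangle$ for inaccessible $\alpha$, with the convention $F(\langle\alpha\rangle):=\{\varnothing\}$.

The class $\mathrm{MS}$ of *measure sequences* is the largest class of such sequences in which every measure of every member concentrates on the class. It is obtained by thinning out $\omega$ times.

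**Definition 3.2.** For $u\in\mathrm{MS}$, a condition in $\mathbb R_u$ is a sequence $p=\langle(w_i,A_i)\mid i\le n\rangle$ such that

1. $w_n=u$, and for all $i$ we have $w_i\in\mathrm{MS}$, $A_i\subseteq\mathrm{MS}$ and $A_i\in F(w_i)$;
2. $w_i\in V_{\kappa_v}$ whenever $i<n$ and $v\in A_{i+1}\cup\{w_{i+1}\}$.

A condition extends $p$ if it is obtained by shrinking the sets $A_i$ and inserting finitely many pairs. A pair $(v,B)$ inserted between $w_{i-1}$ and $w_i$ (or before $w_0$, if $i=0$) must satisfy $v\in A_i$ and $B\subseteq A_i$. The extension is *direct* if nothing is inserted. The *stem* of $p$ is $p$ without its last pair; it belongs to $V_{\kappa_u}$.

For the rest of this section, fix $u\in\mathrm{MS}$ derived from $j\colon V\to M$, with $\kappa_u=\kappa$, $\ell:=\ell_u$ and $\mathrm{cf}(\ell)>\kappa$. The letters $v,w$ range over $\mathrm{MS}\cap V_\kappa$.

Let $G$ be $\mathbb R_u$-generic, and let $W$ be the set of all $w$ occurring in stems of members of $G$. For $w\in W$, let $G_w$ be the set of all $r\in\mathbb R_w$ that are initial segments of members of $G$. "For all large $w$" refers to the size of $\kappa_w$.

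**Fact 3.3** (Radin, Mitchell; see [Git10, section 5.1])**.**

1. Conditions with the same stem are compatible, so $\mathbb R_u$ is $\kappa^+$-cc. It preserves all cardinals and the value of $2^\kappa$.
2. Every condition has a direct extension deciding any given sentence.
3. For $w\in W$, the filter $G_w$ is $\mathbb R_w$-generic over $V$. The map $w\mapsto\kappa_w$ is injective on $W$.
4. Since $\mathrm{cf}(\ell)>\kappa$, the cardinal $\kappa$ is inaccessible in $V[G]$.

**Observation 3.4.** Let $0<\xi<\ell$, and let "$\xi$-almost all" refer to the $\kappa$-complete ultrafilter $u(\xi)$. Since $j$ fixes $V_\kappa$ pointwise and $j(A)\cap V_\kappa=A$ for $A\subseteq V_\kappa$, we have:

1. *Normality.* If $A_y\in u(\xi)$ for all $y\in V_\kappa$, then $\{w\mid\forall\,y\in V_{\kappa_w}\colon w\in A_y\}\in u(\xi)$. The same holds for $F(u)$. In particular, a function with $s(w)\in V_{\kappa_w}$ is constant $\xi$-almost everywhere.
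2. Let $\xi\ge2$. If $A\in F(u{\restriction}\xi)$, then $A\cap V_{\kappa_w}\in F(w)$ for $\xi$-almost all $w$. Conversely, suppose that $A_w\in F(w)$ for $\xi$-almost all $w$. Then $A:=j(w\mapsto A_w)(u{\restriction}\xi)$ is in $F(u{\restriction}\xi)$, and $A_w=A\cap V_{\kappa_w}$ for $\xi$-almost all $w$.

By density, a set in $F(u)$ contains all large $w\in W$, and a set in $u(\xi)$ contains unboundedly many $w\in W$.

We now attach to each name for a subset of $\kappa$ a name for each of the smaller posets $\mathbb R_w$.

**Definition 3.5.** Let $r\in\mathbb R_w$, and let $\phi$ be a sentence of the forcing language of $\mathbb R_u$. Write $r\Vdash^*\phi$ if some condition of the form $r^\frown(u,B)$ forces $\phi$. For an $\mathbb R_u$-name $\dot x$ for a subset of $\kappa$, define the $\mathbb R_w$-name
$$\dot x^w:=\{(\check\beta,r)\mid\beta<\kappa_w,\ r\in\mathbb R_w,\ r\Vdash^*\beta\in\dot x\}.$$

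The relation $\Vdash^*$ persists when $r$ is strengthened, and it never holds for both $\phi$ and $\neg\phi$. Hence, for $\beta<\kappa_w$,
$$r\Vdash^*\beta\in\dot x\ \Rightarrow\ r\Vdash\beta\in\dot x^w,\qquad r\Vdash^*\beta\notin\dot x\ \Rightarrow\ r\Vdash\beta\notin\dot x^w.\tag{$*$}$$
By Fact 3.3 (2), densely many $r\in\mathbb R_w$ satisfy $r\Vdash^*\phi$ or $r\Vdash^*\neg\phi$.

**Lemma 3.6** (local reading)**.**

*(a) In $V$, assign to each $w$ a set $\Phi_w$ of fewer than $\kappa$ many sentences. Then for all large $w\in W$: if $\phi\in\Phi_w$ and $r\Vdash^*\phi$ for some $r\in G_w$, then $\phi$ holds in $V[G]$.*

*(b) Let $\langle\dot y_\alpha\mid\alpha<\kappa\rangle\in V$ be a sequence of names for subsets of $\kappa$. Then for all large $w\in W$ and all $\alpha<\kappa_w$, we have $\dot y_\alpha[G]\cap\kappa_w=\dot y_\alpha^w[G_w]$.*

*Proof.* (a) As $|\mathbb R_w|<\kappa$, there is a single $B_w\in F(u)$ such that $r^\frown(u,B_w)$ forces $\phi$ whenever $r\in\mathbb R_w$, $\phi\in\Phi_w$ and $r\Vdash^*\phi$. By normality and density, $G$ contains a condition $t^\frown(u,A)$ such that $v\in B_w$ whenever $v\in A$ and $w\in V_{\kappa_v}$.

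Let $w\in W$ lie above $t$, and let $r\in G_w$. Choose $q\in G$ below both $t^\frown(u,A)$ and a condition beginning with $r$. All sequences in the stem of $q$ after $w$ belong to $B_w$, and all sets of $q$ after $w$ are contained in $B_w$. So $q\le r^\frown(u,B_w)$, which proves (a).

(b) Let $\Phi_w$ consist of the sentences $\beta\in\dot y_\alpha$ and their negations, for $\alpha,\beta<\kappa_w$. By genericity, $G_w$ decides each of them in the sense of $\Vdash^*$. Apply (a) and $(*)$. ☐

**Definition 3.7.** Let $0<\xi<\ell$.

1. We call $\xi$ *isolated* if some $N_\xi\in u(\xi)$ belongs to no other measure of $u$. In this case, fix such a set and define, in $V[G]$,
$$f_\xi(\alpha):=\min\{\kappa_w\mid w\in W\cap N_\xi,\ \kappa_w>\alpha\}.$$
2. Two names $\dot x,\dot y$ for subsets of $\kappa$ are *$\xi$-apart* if $\mathbb R_w$ forces $\dot x^w\ne\dot y^w$ for $\xi$-almost all $w$.

If $\xi$ is isolated and $Z\in u(\xi)$, then $Z\cup(V_\kappa\smallsetminus N_\xi)\in F(u)$. Therefore
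$$\text{all large }w\in W\cap N_\xi\text{ belong to }Z.\tag{$**$}$$

**Lemma 3.8** (counting)**.** *Let $\xi$ be isolated, and let $\langle\dot x_i\mid i\in I\rangle\in V$ be pairwise $\xi$-apart. Then in $V[G]$, each member of $\mathcal J_{f_\xi}$ contains $\dot x_i[G]$ for at most $\kappa$ many $i$.*

*Proof.* Let $\sigma\in V[G]$ have height $f_\xi$. Choose a sequence $\langle\dot y_\alpha\mid\alpha<\kappa\rangle\in V$ of names for subsets of $\kappa$ such that $\dot y_\alpha[G]\in[\sigma(\alpha)]$ for all $\alpha$. In $V$, let
$$I_0:=\{i\in I\mid\text{for some }\alpha<\kappa,\ \dot x_i\text{ and }\dot y_\alpha\text{ are not }\xi\text{-apart}\}.$$

We first show that $|I_0|\le\kappa$. For $i\in I_0$, choose a witness $\alpha_i$. For $\xi$-almost all $w$, some condition in $\mathbb R_w$ forces $\dot x_i^w=\dot y_{\alpha_i}^w$. By normality, $\xi$-almost all of these conditions have the same stem $s_i\in V_\kappa$.

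Suppose that $(\alpha_i,s_i)=(\alpha_k,s_k)$. Then for $\xi$-almost all $w$, the conditions chosen for $i$ and $k$ are compatible, and a common extension forces $\dot x_i^w=\dot x_k^w$. Hence $i=k$. So $I_0$ injects into $\kappa\times V_\kappa$.

Now let $i\notin I_0$. By normality,
$$Z:=\{w\mid\forall\,\alpha<\kappa_w\colon\ \mathbb R_w\text{ forces }\dot x_i^w\ne\dot y_\alpha^w\}\in u(\xi).$$
By $(**)$ and Lemma 3.6 (b), for all large $w\in W\cap N_\xi$ and all $\alpha<\kappa_w$,
$$\dot x_i[G]\cap\kappa_w\ne\dot y_\alpha[G]\cap\kappa_w.$$
For large $\alpha$, this applies to the $w$ with $\kappa_w=f_\xi(\alpha)$, and gives $\dot x_i[G]\notin[\sigma(\alpha)]$. Hence $\dot x_i[G]\notin[\sigma]_\infty$. ☐

The ordinal $1$ is always isolated, with $N_1:=\{w\mid\ell_w=1\}$.

**Corollary 3.9.** *In $V[G]$, the set $2^\kappa\cap V$ is $f_1$-Luzin and has size $2^\kappa$.*

*Proof.* For $x\in V$, the name $\check x^w$ is forced to equal $x\cap\kappa_w$. So the check names of different sets are $1$-apart. ☐

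The first measure also provides the parameters for the localisation cardinals.

**Lemma 3.10.** *Every ordinal $\zeta<2^\kappa$ has the form $j(y)(\kappa)$ for some $y\in\kappa^\kappa$.*

*Proof.* For $\alpha<\kappa$, let $e(\alpha)$ map $\mathcal P(\alpha)$ onto the cardinal $2^{|\alpha|}$. Then $j(e)(\kappa)$ maps $\mathcal P(\kappa)$ onto $(2^\kappa)^M\ge2^\kappa$. Choose $a\subseteq\kappa$ with $j(e)(\kappa)(a)=\zeta$, and put $y(\alpha):=e(\alpha)(a\cap\alpha)$. ☐

**Proposition 3.11.** *Assume $V_{\kappa+2}\subseteq M$, and let $\theta$ be a cardinal with $\kappa\le\theta<2^\kappa$. In $V[G]$, there are $c,h$ whose four localisation and anti-localisation cardinals equal $\theta^+$.*

*Proof.* This is the usual computation of a scale in a Prikry-type extension. The hypothesis gives $(\theta^+)^M=\theta^+$. By Lemma 3.10, choose $g$ with $j(g)(\kappa)=\theta$ such that each $g(\alpha)$ is an infinite cardinal $\ge\alpha$. For $\zeta<\theta^+$, choose $y_\zeta\in\prod_\alpha g(\alpha)^+$ with $j(y_\zeta)(\kappa)=\zeta$. By $(**)$, these functions are $<^*$-increasing on $T:=\{\alpha\mid\langle\alpha\rangle\in W\}$.

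Given a name $\dot y$ for a member of $\prod_\alpha g(\alpha)^+$, put
$$z(\alpha):=\sup\{\gamma+1\mid\exists\,r\in\mathbb R_{\langle\alpha\rangle}\colon r\Vdash^*\dot y(\alpha)=\gamma\}$$
for inaccessible $\alpha$. Since $|\mathbb R_{\langle\alpha\rangle}|\le\alpha$, we have $z(\alpha)<g(\alpha)^+$.

Apply Lemma 3.6 (a) to the sentences $\dot y(\alpha)=\gamma$ for $\gamma<g(\alpha)^+$ and their negations. It gives $\dot y[G](\alpha)<z(\alpha)$ for all large $\alpha\in T$. By $(**)$, $z$ eventually agrees on $T$ with $y_\zeta$, where $\zeta:=j(z)(\kappa)$. So the functions $y_\zeta{\restriction}T$ are cofinal. Enumerate $T$ in order type $\kappa$ and apply Lemma 2.4. ☐

## 4. Measures and More Measures

To handle new subsets of $\kappa$, we need isolated measures arbitrarily late in the sequence.

**Definition 4.1.** A measure sequence $u$ with $\kappa_u=\kappa$ is *suitable* if

- (S1) $\mathrm{cf}(\ell_u)>\kappa$, and
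- (S2) the isolated ordinals are cofinal in $\ell_u$.

**Fact 4.2** (Cummings and Woodin; see [Git10, section 5.1])**.** Let $j\colon V\to M$ have critical point $\kappa$, with $V_{\kappa+2}\subseteq M$ and ${}^\kappa M\subseteq M$. Then a sequence $u_j$ of length $(2^\kappa)^+$ is derived from $j$, and all its non-empty proper initial segments belong to $\mathrm{MS}$.

This is usually stated for extender embeddings. Passing to a sufficiently long extender derived from $j$ does not change $u_j$.

The next lemma is the standard repeat point argument, in the form we need.

**Lemma 4.3.** *Let $u$ be suitable and $\theta\ge2^\kappa$. Let $j\colon V\to M$ have critical point $\kappa$, with $j(\kappa)>\theta$ and ${}^\theta M\subseteq M$. If $u\in j(A)$ for every $A\in F(u)$, then $\mathbb R_u$ forces that $\kappa$ is $\theta$-supercompact.*

*Proof.* In $M$, the sequence $u$ is a measure sequence of rank below $j(\kappa)$, and $M$ computes $\mathbb R_u$ correctly. So Definition 3.5, applied in $M$ to $j(u)$, defines $p\Vdash^*\phi$ for $p\in\mathbb R_u$ and sentences $\phi$ of $j(\mathbb R_u)$. Given a generic $G\subseteq\mathbb R_u$, call $\phi$ *accepted* if $p\Vdash^*\phi$ for some $p\in G$. The accepted sentences form a complete consistent theory, which has two further properties.

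(i) *If $\phi(\tau)$ holds in $V[G]$, then $\phi(j(\tau))$ is accepted.* Let $p=s^\frown(u,A)\in G$ force $\phi(\tau)$. Since $u\in j(A)$ and $A\subseteq j(A)$, some condition $p^\frown(j(u),B)$ extends $j(p)=s^\frown(j(u),j(A))$.

(ii) *If $\langle\tau_\alpha\mid\alpha<\theta\rangle\in M$ and each $\phi(\tau_\alpha)$ is accepted, then so is $\forall\,\alpha<\theta\colon\phi(\tau_\alpha)$.* Some $p\in G$ forces the hypothesis. So for each $\alpha$, the conditions $q$ with $q\Vdash^*\phi(\tau_\alpha)$ are dense below $p$. In $M$, intersect witnesses for all these pairs $(q,\alpha)$ to obtain one $B\in F(j(u))$. Any extension of $p^\frown(j(u),B)$ can be made to force $\phi(\tau_\alpha)$ by strengthening its part in $\mathbb R_u$. Hence $p^\frown(j(u),B)$ forces every $\phi(\tau_\alpha)$.

In $V[G]$, let $\mathcal U$ consist of the sets $\dot Y[G]\subseteq\mathcal P_\kappa(\theta)$ for which "$j[\theta]\in j(\dot Y)$" is accepted. By (i), this does not depend on the name, and $\mathcal U$ is an ultrafilter. It contains $\{z\mid\gamma\cup\{\alpha\}\subseteq z\}$ for all $\gamma<\kappa$ and $\alpha<\theta$. By (ii) and ${}^\theta M\subseteq M$, it is closed under diagonal intersections. So $\mathcal U$ is fine, normal and $\kappa$-complete. ☐

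**Theorem 4.4.**

*(a) If $\kappa$ is $(\kappa+2)$-strong and $\lambda$ is regular with $\kappa<\lambda\le2^\kappa$, then there is a suitable sequence of length $\lambda$.*

*(b) If $\kappa$ is supercompact and $2^{\kappa^+}=2^\kappa$, then there is a suitable $u$ with $\kappa^+<\mathrm{cf}(\ell_u)\le2^\kappa$ such that $\mathbb R_u$ preserves the supercompactness of $\kappa$.*

*Proof.* (a) Take $j$ as in Fact 4.2, and let $u:=u_j{\restriction}\lambda$. For $0<\xi<\lambda$, Lemma 3.10 gives $y$ with $j(y)(\kappa)=\xi$. The set $\{w\mid\ell_w=y(\kappa_w)\}$ belongs to $u(\eta)$ exactly when $\eta=\xi$.

(b) Fix $\theta\ge2^\kappa$ and a $\theta$-supercompactness embedding $j\colon V\to M$. As $V_\kappa$ has only $2^\kappa$ subsets, there is a least $\rho$ with $1<\rho<(2^\kappa)^+$ such that
$$u_j(\rho)\subseteq\bigcup_{0<\xi<\rho}u_j(\xi).$$
Let $u:=u_j{\restriction}\rho$. Taking complements gives $F(u)\subseteq u_j(\rho)$, that is, $u\in j(A)$ for all $A\in F(u)$.

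For $0<\xi<\rho$, choose $A\in u_j(\xi)$ lying in no earlier measure, and put
$$N_\xi:=\{w\in A\mid A\cap V_{\kappa_w}\text{ belongs to no measure of }w\}.$$
Then $N_\xi\in u_j(\eta)$ exactly when $u_j(\eta)$ is the first measure containing $A$, that is, when $\eta=\xi$. So every such $\xi$ is isolated.

We claim that $\rho$ is a limit ordinal of cofinality greater than $\kappa^+$. Otherwise there is a family $\mathcal N$ of at most $\kappa^+$ many of the sets $N_\xi$ such that $\rho=\sup\{\xi+1\mid N_\xi\in\mathcal N\}$.

For $\alpha<\kappa$, choose a map $e(\alpha)\colon\mathcal P(\alpha)\to[V_{\alpha+1}]^{\le\alpha^+}$ which is surjective whenever this is possible. Since $2^{\kappa^+}=2^\kappa$ and $M$ is closed under $2^\kappa$-sequences, $j(e)(\kappa)$ maps $\mathcal P(\kappa)$ onto $[V_{\kappa+1}]^{\le\kappa^+}$. Choose $a\subseteq\kappa$ with $j(e)(\kappa)(a)=\mathcal N$, and let
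$$B:=\{w\mid\text{each member of }e(\kappa_w)(a\cap\kappa_w)\text{ belongs to some measure of }w\}.$$
Then $B\in u_j(\eta)$ if and only if each member of $\mathcal N$ belongs to a measure of $u_j{\restriction}\eta$, which happens if and only if $\eta\ge\rho$. So $B$ lies in $u_j(\rho)$ and in no earlier measure. This contradicts the choice of $\rho$.

Thus $u$ is suitable and $\kappa^+<\mathrm{cf}(\ell_u)\le2^\kappa$. By Lemma 4.3, $\mathbb R_u$ preserves $\theta$-supercompactness. The sequences obtained in this way all lie in $H((2^\kappa)^+)$, so the same $u$ arises for arbitrarily large $\theta$. This $u$ is as required. ☐

## 5. The Last Act

It remains to compute what a suitable sequence forces.

**Theorem 5.1.** *Let $u$ be suitable and $\lambda:=\mathrm{cf}(\ell_u)$. Then $\mathbb R_u$ forces that $\kappa$ is inaccessible and that*

*(a) $\mathrm{add}(\mathcal M_\kappa)=\mathrm{cov}(\mathcal M_\kappa)=\mathrm{non}(\mathcal{SN}_\kappa)=\kappa^+$ and $\mathrm{non}(\mathcal M_\kappa)=\mathrm{cof}(\mathcal M_\kappa)=\mathrm{cov}(\mathcal{SN}_\kappa)=2^\kappa$;*

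*(b) $\mathfrak b_\kappa=\mathfrak d_\kappa=\lambda$;*

*(c) every $X\subseteq2^\kappa$ with $\kappa<|X|<\lambda$ is $f$-Luzin for some $f$;*

*(d) $\mathrm{BC}(\kappa)$ holds if and only if $\lambda>\kappa^+$.*

We keep the notation of section 3. The next two lemmata show that a dense set reflects along all sufficiently late measures. They are a version of the analysis behind Fact 3.3 (4), and we give direct proofs.

**Lemma 5.2** (gluing)**.** *Let $E\subseteq[2,\ell)$ be cofinal in $\ell$, and let $A_\xi\in F(u{\restriction}\xi)$ for $\xi\in E$. Then there is $A\in F(u)$ with the following property: whenever $v_0,\dots,v_n\in A$ and $v_i\in V_{\kappa_{v_{i+1}}}$ for all $i<n$, some $A_\xi$ contains all the $v_i$.*

*Proof.* For a finite $y\subseteq V_\kappa$, let $E_y:=\{\xi\in E\mid y\subseteq A_\xi\}$. Call $y$ *frequent* if $E_y$ is cofinal in $\ell$. The empty set is frequent. For frequent $y$, put
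$$B_y:=\{z\in V_\kappa\mid y\cup\{z\}\text{ is frequent}\}.$$
Since $\mathrm{cf}(\ell)>|V_\kappa|$, a single $\xi_0<\ell$ bounds $E_{y\cup\{z\}}$ for all $z\in V_\kappa\smallsetminus B_y$. Hence $A_\xi\subseteq B_y$ for every $\xi\in E_y$ above $\xi_0$. As $E_y$ is cofinal, $B_y\in F(u)$.

By normality, the set
$$A:=\{v\mid v\in B_y\text{ for every frequent }y\in V_{\kappa_v}\}$$
belongs to $F(u)$. For $v_0,\dots,v_n$ as in the statement, induction on $i$ shows that $\{v_0,\dots,v_i\}$ is frequent. ☐

For a dense open $D\subseteq\mathbb R_u$, say that $w$ *captures* $D$ if
$$D_w:=\{r\in\mathbb R_w\mid r^\frown(u,B)\in D\text{ for some }B\}$$
is dense in $\mathbb R_w$.

**Lemma 5.3** (capturing)**.** *Let $D\subseteq\mathbb R_u$ be dense open. For all sufficiently large $\xi<\ell$, $\xi$-almost all $w$ capture $D$.*

*Proof.* Suppose that this fails for all $\xi$ in a cofinal set $E\subseteq[2,\ell)$. For each $w$ that does not capture $D$, choose $r_w\in\mathbb R_w$ with no extension in $D_w$. By Observation 3.4, for each $\xi\in E$ there are a stem $s_\xi\in V_\kappa$ and a set $A_\xi\in F(u{\restriction}\xi)$ such that
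$$r_w=s_\xi{}^\frown(w,A_\xi\cap V_{\kappa_w})\quad\text{for }\xi\text{-almost all }w.$$
Since $\mathrm{cf}(\ell)>\kappa$, we may assume that all $s_\xi$ equal one stem $s$. By Observation 3.4 (2),
$$A'_\xi:=\{v\in A_\xi\mid\ell_v=1\text{ or }A_\xi\cap V_{\kappa_v}\in F(v)\}\in F(u{\restriction}\xi).$$
Apply Lemma 5.2 to the sets $A'_\xi$. Shrink the resulting $A$ so that $s^\frown(u,A)$ is a condition.

Choose an extension $p\in D$ of $s^\frown(u,A)$. Write $p=t_0{}^\frown t_1{}^\frown(u,B)$, where $t_1$ consists of the pairs inserted above $s$. The measure sequences in $t_1$ come from $A$, so there is $\xi\in E$ such that they all lie in $A'_\xi$. Let $t_1'$ be obtained from $t_1$ by intersecting each of its sets with $A_\xi$. By the definition of $A'_\xi$, these sets remain in their filters.

Now $\xi$-almost all $w$ satisfy
$$w\in B,\qquad B\cap A_\xi\cap V_{\kappa_w}\in F(w),\qquad r_w=s^\frown(w,A_\xi\cap V_{\kappa_w}).$$
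Fix such a $w$, and put
$$r:=t_0{}^\frown t_1'{}^\frown(w,B\cap A_\xi\cap V_{\kappa_w}).$$
Then $r\le r_w$ in $\mathbb R_w$. On the other hand, $r^\frown(u,\{v\in B\mid w\in V_{\kappa_v}\})$ extends $p$, so $r\in D_w$. This contradicts the choice of $r_w$. ☐

**Corollary 5.4** (separation)**.** *If $\dot x$ and $\dot y$ are forced to be different subsets of $\kappa$, then they are $\xi$-apart for all sufficiently large $\xi<\ell$.*

*Proof.* Let $D$ be the set of conditions $p$ for which there are $v$ in the stem of $p$ and $\beta<\kappa_v$ such that $p\Vdash\beta\in\dot x\smallsetminus\dot y$ or $p\Vdash\beta\in\dot y\smallsetminus\dot x$. This set is dense open. By $(*)$, every $r\in D_w$ forces $\dot x^w\ne\dot y^w$. So $\mathbb R_w$ forces this whenever $w$ captures $D$, and Lemma 5.3 applies. ☐

**Corollary 5.5** (domination)**.** *If $f\in\kappa^\kappa\cap V[G]$, then $f<^*f_\xi$ for all sufficiently large isolated $\xi<\ell$.*

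*Proof.* Let $\dot f$ be a name for $f$ that is forced to lie in $\kappa^\kappa$. For $\alpha<\kappa$, let $D^\alpha$ be the dense open set of conditions that force $\dot f(\alpha)<\kappa_v$ for some $v$ in their stem. By Lemma 5.3, $\mathrm{cf}(\ell)>\kappa$ and normality, the set
$$Z:=\{w\mid w\text{ captures }D^\alpha\text{ for all }\alpha<\kappa_w\}$$
belongs to $u(\xi)$ for all sufficiently large $\xi$. Fix such a $\xi$ which is isolated.

If $w\in W\cap Z$ and $\alpha<\kappa_w$, then some $r\in G_w$ satisfies $r\Vdash^*\dot f(\alpha)<\kappa_w$. By $(**)$ and Lemma 3.6 (a), $\kappa_w$ is closed under $f$ for all large $w\in W\cap N_\xi$. Hence $f<^*f_\xi$. ☐

*Proof of Theorem 5.1.* By Fact 3.3, $\kappa$ remains inaccessible and $\ell$ keeps its cofinality $\lambda$. Part (a) follows from Corollaries 3.9 and 2.3.

**Bounding and dominating.** By Corollary 5.5 and (S2), any family of fewer than $\lambda$ many functions is bounded by a single $f_\xi$. Moreover, any cofinal set of $\lambda$ many isolated ordinals yields a dominating family. So $\lambda\le\mathfrak b_\kappa\le\mathfrak d_\kappa\le\lambda$.

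**Luzin sets.** Let $X\subseteq2^\kappa$ have size $\nu$ in $V[G]$, where $\kappa<\nu<\lambda$. Take a name for an injective enumeration of $X$. Wherever it fails to be an injection of $\nu$ into $2^\kappa$, replace it by such an injection from $V$. This gives a sequence $\langle\dot x_i\mid i<\nu\rangle\in V$ of names which are forced to be pairwise different and satisfy $X=\{\dot x_i[G]\mid i<\nu\}$.

There are fewer than $\lambda$ many pairs of these names. By Corollary 5.4 and (S2), the names are pairwise $\xi$-apart for some isolated $\xi$. By Lemma 3.8, $X$ is $f_\xi$-Luzin.

**The Borel conjecture.** If $\lambda>\kappa^+$, then by (c) no set of size $\kappa^+$ has strong measure zero. Sets of size at most $\kappa$ always do, so $\mathrm{BC}(\kappa)$ holds. If $\lambda=\kappa^+$, then $\mathrm{BC}(\kappa)$ fails by (b) and Proposition 2.5 (a). ☐

*Proof of the Main Theorem.* By Laver [Lav78], a $\kappa$-cc poset of size $\kappa$ makes the supercompactness of $\kappa$ indestructible under ${<}\kappa$-directed closed forcing. We force with this poset first.

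For (b), add $\mu$ many Cohen subsets of $\kappa$, so that $2^\kappa=\mu$ and $\kappa$ is still supercompact. Take $u$ of length $\lambda$ from Theorem 4.4 (a), and apply Theorem 5.1.

For (a), let $\mu$ be a singular strong limit cardinal of cofinality $\kappa^{++}$, and add $\mu$ many Cohen subsets of $\kappa$. Then $2^\kappa=2^{\kappa^+}=\mu$. Take $u$ from Theorem 4.4 (b). Since $\mu$ is singular, $\kappa^+<\mathrm{cf}(\ell_u)<\mu$. So $\mathbb R_u$ preserves the supercompactness of $\kappa$ and, by Theorem 5.1, forces $\mathrm{BC}(\kappa)$ together with the stated inequalities.

In both cases, $u$ is derived from an embedding with $V_{\kappa+2}\subseteq M$, so Proposition 3.11 gives the last assertion. ☐

## 6. Open Questions

By Theorems 4.4 (a) and 5.1, a $(\kappa+2)$-strong cardinal with $2^\kappa>\kappa^+$ suffices to force $\mathrm{BC}(\kappa)$. The lower bound from Proposition 2.5 is only two inaccessible cardinals.

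**Question C.** *What is the consistency strength of $\mathrm{BC}(\kappa)$ for inaccessible $\kappa$? Does it imply that $0^\#$ exists?*

Our argument depends on reflection to smaller cardinals, so it says nothing about small inaccessibles.

**Question D.** *Can $\mathrm{BC}(\kappa)$ hold at the least inaccessible cardinal?*

Finally, suitable sequences always force $\mathrm{cov}(\mathcal M_\kappa)=\kappa^+$ and $\mathfrak b_\kappa=\mathfrak d_\kappa$.

**Question E.** *Are the following consistent for inaccessible $\kappa$?*

- *(Q1) $\kappa^+<\mathrm{add}(\mathcal M_\kappa)<\mathfrak b_\kappa$.*
- *(Q2) $\mathrm{BC}(\kappa)$ together with $\mathfrak b_\kappa<\mathfrak d_\kappa$.*

## References

[BBFM18] J. Brendle, A. Brooke-Taylor, S.-D. Friedman and D. C. Montoya, *Cichoń's diagram for uncountable cardinals*, Israel J. Math. 225 (2018).

[BN19] O. Ben-Neria, *Diamonds, compactness, and measure sequences*, J. Math. Log. 19 (2019).

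[BNG15] O. Ben-Neria and M. Gitik, *On the splitting number at regular cardinals*, J. Symb. Log. 80 (2015).

[CKM24] M. A. Cardona, L. D. Klausner and D. A. Mejía, *Continuum many different things: localisation, anti-localisation and Yorioka ideals*, Ann. Pure Appl. Logic 175 (2024).

[CS] N. S. Chapman and J. P. Schürz, *Strong measure zero sets on $2^\kappa$ for $\kappa$ inaccessible*, J. Symb. Log.

[Git10] M. Gitik, *Prikry-type forcings*, in: Handbook of Set Theory, Springer, 2010.

[GKSW14] M. Goldstern, J. Kellner, S. Shelah and W. Wohofsky, *Borel conjecture and dual Borel conjecture*, Trans. Amer. Math. Soc. 366 (2014).

[GS13] F. Galvin and M. Scheepers, *Borel's conjecture in topological groups*, J. Symb. Log. 78 (2013).

[Hal96] A. Halko, *Negligible subsets of the generalized Baire space $\omega_1^{\omega_1}$*, Ann. Acad. Sci. Fenn. Math. Diss. 107 (1996).

[HS01] A. Halko and S. Shelah, *On strong measure zero subsets of ${}^\kappa2$*, Fund. Math. 170 (2001).

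[KKLW23] Y. Khomskii, M. Koelbing, G. Laguzzi and W. Wohofsky, *Laver trees in the generalized Baire space*, Israel J. Math. 255 (2023).

[KLLS16] Y. Khomskii, G. Laguzzi, B. Löwe and I. Sharankou, *Questions on generalised Baire spaces*, Math. Log. Q. 62 (2016).

[KM22] L. D. Klausner and D. A. Mejía, *Many different uniformity numbers of Yorioka ideals*, Arch. Math. Logic 61 (2022).

[Lav76] R. Laver, *On the consistency of Borel's conjecture*, Acta Math. 137 (1976).

[Lav78] R. Laver, *Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing*, Israel J. Math. 29 (1978).

[Mit82] W. Mitchell, *How weak is a closed unbounded ultrafilter?*, in: Logic Colloquium '80, North-Holland, 1982.

[Rad82] L. B. Radin, *Adding closed cofinal sequences to large cardinals*, Ann. Math. Logic 22 (1982).

[RS17] D. Raghavan and S. Shelah, *Two inequalities between cardinal invariants*, Fund. Math. 237 (2017).

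[She20] S. Shelah, *On $\mathrm{CON}(\mathfrak d_\lambda>\mathrm{cov}_\lambda(\mathrm{meagre}))$*, Trans. Amer. Math. Soc. 373 (2020).

[vdV25] T. van der Vlugt, *Cardinal characteristics on bounded generalised Baire spaces*, Ann. Pure Appl. Logic 176 (2025).

[Yor02] T. Yorioka, *The cofinality of the strong measure zero ideal*, J. Symb. Log. 67 (2002).
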